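\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{{\cal U}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cT}{{\cal T}}
\title{The threshold degree for counting Hamilton cycles\\ in pseudo-random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the problem of counting Hamilton cycles in $(n,d,\lambda)$-graphs, with $d/\lambda$ at least a large constant, undergoes a computational transition at $d=(\log n)^{1/2+o(1)}$:
\begin{enumerate}
\item if $d\ge(\log n)^{1/2+\delta}$, then the count is given, up to a polynomial factor, by a convex minimization problem, and can be approximated to any inverse polynomial relative error in randomized polynomial time;
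\item if only $d\ge(\log n)^{1/2-\delta}$ is assumed, then it is NP-hard to approximate the count within a factor $\exp(n^{1-\delta})$.
\end{enumerate}
For every large constant $d$ it is NP-hard to approximate the count within a factor exponential in $n$, although all the graphs in question are Hamiltonian.
\end{abstract}

\section{Introduction}

This paper asks how accurately the number of Hamilton cycles of a sparse pseudo-random graph can be determined. The answer depends on the degree, and we locate the degree at which it changes.

We begin with what is known about the number $h(G)$ of Hamilton cycles. A random graph of density $p$ typically has $n!p^n(1+o(1))^n$ of them, throughout the range where it is Hamiltonian \cite{Jan,GK}. Estimates of the same form hold for dense pseudo-random graphs \cite{Fri} and for regular Dirac graphs \cite{CK}. Much higher precision can be reached algorithmically: there are polynomial time randomized approximation schemes for graphs of minimum degree $(1/2+\eps)n$ \cite{DFJ} and for random regular graphs \cite{FJMRW}. For sparse deterministic graphs the standard model is the following.

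\begin{defin}
An {\em $(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, other than the first, have absolute value at most $\lambda$.
\end{defin}

The existence problem in this model is well understood. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} confirmed the conjecture of Krivelevich and Sudakov \cite{KS} that a large constant ratio $d/\lambda$ forces a Hamilton cycle. For degrees above a suitable power of $\log n$, any constant spectral gap suffices \cite{BJ,Mu}.

As for counting, Krivelevich \cite{Kri} proved that
\begin{equation}\label{kri}
h(G)=n!(d/n)^n(1+o(1))^n
\end{equation}
if $d/\lambda\ge(\log n)^{1+\eps}$ and $\log d\cdot\log(d/\lambda)\gg\log n$, and asked about polylogarithmic degrees. His proof compares $h(G)$ with the permanent of the adjacency matrix, a quantity that can be approximated efficiently for every graph \cite{JSV}. One might therefore hope that $h(G)$ can be pinned down accurately in every good expander. We show that this is so down to degree about $\sqrt{\log n}$, and, unless $\mathrm{NP}=\mathrm{RP}$, no further.

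\begin{thm}\label{th1}
For every $0<\delta<1/2$ there is $C_0$ such that the following holds for all $(n,d,\lambda)$-graphs $G$ with
$$
d/\lambda\ge C_0,\qquad d\ge(\log n)^{1/2+\delta}.
$$
\begin{enumerate}
\item $\log h(G)=n\log d+\min\Psi+O(\log n)$, where $\Psi$ is the convex function of $n$ variables defined in (\ref{Psi}) below, with $P=A_G/d$.
\item There is a randomized algorithm which, given $G$ and $\xi\in[e^{-\sqrt n},1)$, runs in time polynomial in $n/\xi$ and with probability at least $3/4$ returns $h(G)$ within a factor $1\pm\xi$.
\end{enumerate}
\end{thm}

\begin{thm}\label{th2}
For every $0<\delta<1/2$ there is $d_0$ such that each of the following problems on $(n,d,d^{1-\delta/30})$-graphs $G$ is NP-hard.
\begin{enumerate}
\item For any fixed $d\ge d_0$, approximate $h(G)$ within a factor $\exp\big(n\,e^{-d^{2+\delta}}\big)$.
\item Given that $d\ge(\log n)^{1/2-\delta}$, approximate $h(G)$ within a factor $\exp(n^{1-\delta})$.
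\end{enumerate}
\end{thm}

The graphs in Theorem \ref{th2} satisfy the spectral assumption of Theorem \ref{th1} with much room to spare, so the exponent $1/2$ is sharp in both statements. In particular, unless $\mathrm P=\mathrm{NP}$, no formula computable in polynomial time gives $h(G)$ up to a factor $(1+o(1))^n$ for expanders of a large fixed degree. This contrasts with random regular graphs and with the permanent.

Here is an informal explanation of the exponent. Short cycles bias the frequency with which an edge is used by Hamilton cycles. The degree constraints pass such biases on along paths, without decay, over distances up to about $\log n$. Biases of order $1/d$ do not accumulate: those coming from even cycles cancel, and odd cycles damp their own effect. Biases of order $1/d^2$ do accumulate. If $d^2$ is much smaller than $\log n$, they can be arranged to nearly isolate a subgraph of our choice.

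Several ingredients have predecessors. Gaussian integrals were used to estimate $h(G)$ non-rigorously in \cite{OID,Hig}, and the cancellation of cycles by anticommuting variables is due to McKane \cite{McK} and to Parisi and Sourlas \cite{PS}. For dense matchings and permanents, centering the matrix, integrating over one scalar and absorbing the quadratic terms into the Gaussian is carried out rigorously in \cite{Yi} and in \cite{Anw}, the latter following Divoux and Wang. Our series is the analogue of the Thouless--Anderson--Palmer and Plefka expansion \cite{TAP,Ple}, and we prove its convergence by polymer renormalization in the style of Brydges and Yau \cite{BY}. The fact that an edge of a regular graph can have an extreme frequency in perfect matchings appears in \cite{ACFK}.

Section \ref{sec2} fixes notation and Section \ref{sec3} collects the tools. Theorems \ref{th1} and \ref{th2} are proven in Sections \ref{sec4} and \ref{sec5}. Section \ref{sec6} lists some remaining questions.

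\section{Definitions and notation}\label{sec2}

Let $|V|=n$. A {\em weight matrix} is a complex symmetric $V\times V$ matrix $Q$ with zero diagonal. For a multigraph $\omega$ with edge multiplicities $\omega_e$ put $Q^\omega=\prod_eQ_e^{\omega_e}$. Let $h(Q)$ be the sum of $Q^H$ over the Hamilton cycles $H$ of the complete graph on $V$. We write $A_G$ for the adjacency matrix of $G$, $J_U$ for that of the complete graph on $U$, and $J=J_V$. The operator norm is $\|Q\|$, and $\|Q\|_1$ is the largest absolute row or column sum. Put $D_v=\sum_{e\ni v}Q_e\,\partial/\partial Q_e$.

Vector norms are $|u|_2$ and $|u|_\infty$, and $\bar u$ is the mean of the coordinates of $u$. Products, functions and inequalities of vectors are taken coordinatewise, and $uQu$ has entries $u_vQ_{vw}u_w$.

A {\em linear forest} is a spanning union of disjoint paths, where single vertices count as paths. The least number of paths in a linear forest of $H$ is $pc(H)$. The {\em excess} of a connected multigraph is its number of edges minus its number of vertices, plus one. The letters $C,c$ denote positive constants that may change from line to line. They are absolute, except in Section \ref{sec5}, where they may depend on $\delta$. Logarithms are natural.

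\section{Tools}\label{sec3}

\subsection{The linear forest polynomial}

Summing over the linear forests $F$ on $V$, define
\begin{equation}\label{Z}
Z(Q;x)=\sum_F\ \prod_{vw\in F}\Big(\tfrac12Q_{vw}\partial_{x_v}\partial_{x_w}\Big)\prod_{v}x_v^2 .
\end{equation}
Thus $F$ contributes $Q^F\prod_vx_v^{2-\deg_F(v)}$ once for each orientation of its edges that makes all its paths directed. Consequently
\begin{equation}\label{hom}
Z(uQu;ux)=Z(Q;x)\prod_vu_v^2 .
\end{equation}
An oriented linear forest with $j$ paths lies in $(j-1)!$ directed Hamilton cycles, and $\int_0^\infty e^{-nt^2}t^{2j-1}dt=(j-1)!/(2n^j)$. Expanding $P=B+J/n$ therefore gives
\begin{equation}\label{int}
h(P)=h(B)+\int_0^\infty e^{-nt^2}Z(B;t\one)\,\frac{dt}t .
\end{equation}

\subsection{Gaussian convolution}

Attach to each vertex $v$ two commuting generators $a_v,b_v$ and two anticommuting generators $\psi_v,\chi_v$, and list them all as $\Phi=(\Phi_i)$. We consider power series $f=\sum f_\alpha\Phi^\alpha$ that are even in the anticommuting generators; such series commute. The value $f(\varphi)$ is obtained by substituting numbers for the commuting generators and zero for the others.

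A {\em form} is a complex matrix $S$ consisting of a symmetric block on the commuting generators and an antisymmetric block on the others. Let $\Delta_S$ be the homogeneous second order operator with constant coefficients for which $\Delta_S(\Phi_i\Phi_j)=S_{ij}$. Then $e^{\Delta_S}$ acts by Wick's rule: it sums, with the usual signs, over all ways to contract some pairs of factors.

Let $\hat Q$ be the form with entries $Q_{vw}$ at $(a_v,b_w)$ and $-Q_{vw}$ at $(\psi_v,\chi_w)$, and put
$f_0=\prod_v\big((1+a_v)(1+b_v)+\psi_v\chi_v\big)$. Then
\begin{equation}\label{rep}
Z(Q;\one+y)=\big(e^{\Delta_{\hat Q}}f_0\big)\big|_{a=b=y,\ \psi=\chi=0}.
\end{equation}
Indeed, a contraction is a system of disjoint directed paths and cycles. Each cycle occurs once with commuting and once with anticommuting generators, with opposite signs, so only the linear forests survive.

We use the norms $\|f\|_r=\sum_\alpha|f_\alpha|\sqrt{\alpha!}\,r^{|\alpha|}$.

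\begin{lem}\label{norms}
\begin{enumerate}
\item[(a)] $\|fg\|_r\le\|f\|_{2r}\|g\|_{2r}$. If $f$ and $g$ involve disjoint sets of vertices, then $\|fg\|_r\le\|f\|_r\|g\|_r$.
\item[(b)] $|f(\varphi)|\le\|f\|_r\exp(|\varphi|_2^2/2r^2)$.
\item[(c)] $\sum_{i_1,\ldots,i_m}\|\partial_{i_1}\cdots\partial_{i_m}f\|_{r/2}\le m!\,(2/r)^m\|f\|_r$.
\item[(d)] If $\|S\|\le r^2/12$, then $\|e^{\Delta_S}f\|_{r/2}\le\|f\|_r$.
\item[(e)] $\|f\|_r\le{\mathbb E}\sum_\alpha|f_\alpha|\prod_i(2r|g_i|)^{\alpha_i}$, where the $g_i$ are independent standard normal variables.
\item[(f)] $|Z(Q;x)|\le(|x|_\infty+C\|Q\|^{1/2})^{2n}$.
\end{enumerate}
\end{lem}

\Proof Parts (a)--(c) and (e) follow by checking monomials. For (d), note that $e^{\Delta_S}\Phi^\alpha=\sum_\beta\pm\binom\alpha\beta m_\beta\Phi^{\alpha-\beta}$, where $m_\beta$ is the sum over the complete contractions of $\Phi^\beta$. We have $|m_\beta|\le\sqrt{\beta!}\,(e\|S\|)^{|\beta|/2}$. For commuting generators this is Cauchy's estimate for $\exp(\frac12t\cdot St)$ on the torus $|t_i|^2=\beta_i/\|S\|$. For anticommuting ones, $m_\beta^2$ is a principal minor of $S$ up to sign. Hence $\|e^{\Delta_S}\Phi^\alpha\|_{r/2}\le\sqrt{\alpha!}\,(r/2+\sqrt{e\|S\|})^{|\alpha|}$, proving (d). The same bound on $m_\beta$, applied to $\prod_v(a_vb_v+\psi_v\chi_v)$, gives (f). \qed

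We also need the rule for completing the square. Let $\sigma=\zeta\cdot\Phi+\frac12\Phi\cdot\Sigma\Phi$, where $\Sigma$ is a form and $\zeta$ is supported on the commuting generators. Then
\begin{gather}
e^{\Delta_S}(e^\sigma f)(\varphi)=e^{p(\varphi)}\big(e^{\Delta_{S^+}}f\big)(\varphi^+),\label{square}\\
S^+=(I-S\Sigma)^{-1}S,\qquad\varphi^+=(I-S\Sigma)^{-1}(\varphi+S\zeta).\nonumber
\end{gather}
Here $p$ is a quadratic polynomial with $\nabla p=\zeta+\Sigma\varphi^+$. It equals $\sigma(\varphi^+)-\frac12\nabla p\cdot S\nabla p$ plus a term $\mp\frac12{\rm tr}\log(I-S\Sigma)$ for each of the two blocks. For polynomial $f$ this is a standard identity of power series in $S$. By Lemma \ref{norms}(a),(b),(d) it extends to the case where $\|e^\sigma\|_r,\|f\|_r<\infty$, $\|S\|\le cr^2$ and $\|S\|\|\Sigma\|\le1/2$.

\subsection{Polymer expansions}

Let $K=(K_X)$ be a family indexed by the nonempty sets $X\subseteq V$, where $K_X$ involves only generators at $X$. Define
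$$
\Xi(K)=\sum_{\{X_1,\ldots,X_m\}\ {\rm disjoint}}K_{X_1}\cdots K_{X_m},\qquad
|K|_{r,A}=\max_v\sum_{X\ni v}A^{|X|}\|K_X\|_r .
$$
Every $f$ with $f(0)=1$ equals $\Xi(K)$ for a unique {\em canonical} family, in which each monomial of $K_X$ involves every vertex of $X$. Put $[f]_r=|K|_{r,1}$ for this family. Then $|K|_{r/A,A}\le[f]_r$ for $A\ge1$, and $\|f-1\|_r\le e^{n[f]_r}-1$. If $f-1$ has no terms of degree below three, then $[f]_{sr}\le s^3[f]_r$ for $s\le1$.

\begin{lem}\label{KP}
If $|K|_{r,e}\le\nu\le1$, then $\Xi(K)=e^zf$, where $|z|\le\nu n$, $f(0)=1$ and $[f]_r\le\nu$.
\end{lem}

\Proof Declare the product of two monomials with a common vertex to be zero. This gives a commutative Banach algebra under $\|\cdot\|_r$, and does not change $\Xi(K)$. By the theorem of Koteck\'y and Preiss \cite{KP} (see \cite[Theorem 5.4]{FV}), the cluster expansion of $\log\Xi(K)$ converges absolutely, and the clusters containing a given set $X$ have total norm at most $e^{|X|}\|K_X\|_r$. So the clusters covering a given vertex have total norm at most $\nu$. Let $z$ be the constant term of the logarithm. The other terms, grouped by their vertex sets, form the canonical family of $f$. \qed

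The forest formula of Brydges and Kennedy \cite{BK,AR} states that for a smooth function $F$ of variables $(s_{ij})_{1\le i<j\le m}$,
\begin{equation}\label{BKAR}
F(\one)=\sum_{T}\int_{[0,1]^T}\Big(\prod_{ij\in T}\partial_{s_{ij}}F\Big)(s^T(t))\,dt .
\end{equation}
The sum is over the forests on $\{1,\ldots,m\}$. The number $s^T_{ij}(t)$ is the least $t_e$ on the path from $i$ to $j$, or zero if there is no such path. The matrix $s^T(t)$, with ones on the diagonal, is positive semidefinite, so entrywise multiplication by it does not increase operator norms. Finally, Cayley's formula for trees with given degrees yields
\begin{equation}\label{cayley}
\sum_{T\ {\rm tree\ on}\ \{1,\ldots,m\}}\ \prod_i\deg_T(i)!\le8^m(m-1)! .
\end{equation}

\subsection{Ramanujan graphs and path covers}

The next two results are needed only for Theorem \ref{th2}.

\begin{lem}[\cite{LPS}]\label{LPS}
Let $p\equiv1\pmod4$ and $\ell\equiv1\pmod{4p}$ be primes. One can construct, in time polynomial in $\ell$, an $(\ell(\ell^2-1)/2,\,p+1,\,2\sqrt p)$-graph of girth at least $2\log_p\ell$.
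\end{lem}

\begin{lem}[\cite{PY,ALMSS}; see \cite{KMR}]\label{gap}
There are constants $\Delta$ and $c>0$ for which it is NP-hard to distinguish, among graphs $H$ of maximum degree at most $\Delta$, the Hamiltonian ones from those with $pc(H)\ge c|V(H)|$.
\end{lem}

\section{Proof of Theorem \ref{th1}}\label{sec4}

The argument has four steps.
\begin{enumerate}
\item We show that the Legendre transform $\Gamma(Q)$ of $\log Z$ is holomorphic when $\|Q\|_1$ is bounded and $\|Q\|$ is small.
\item We compute the first Taylor coefficients of $\Gamma$ and bound the others.
\item We use (\ref{int}) to express $h(P)$ through a convex function $\Psi$ on a box, provided that $\Psi$ has a near-critical point well inside the box.
\item We prove that such a point exists when $d\ge(\log n)^{1/2+\delta}$.
\end{enumerate}
Only the last step uses the lower bound on $d$ in terms of $n$. The first three will serve again in Section \ref{sec5}.

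\subsection{The Legendre transform}

We integrate the Gaussian in (\ref{rep}) one scale at a time. The following lemma describes one scale. It is essential that $\|Y\|_1$ is only required to be small after multiplication by $\nu$.

\begin{lem}\label{step}
There is $\kappa>0$ with the following property. Let $f(0)=1$ and $[f]_r\le\nu\le\kappa$. Let $Y$ be a form with $\|Y\|\le\kappa r^2$ and $\nu\|Y\|_1\le\kappa r^2$. Then
$$
e^{\Delta_Y}f=e^{z+\sigma}f_+,\qquad\sigma=\zeta\cdot\Phi+\tfrac12\Phi\cdot\Sigma\Phi,
$$
where $f_+-1$ has no terms of degree below three, and each of $|z|/n$, $r|\zeta|_\infty$, $r^2\|\Sigma\|_1$ and $[f_+]_{\kappa r}$ is at most $\nu/\kappa$.
\end{lem}

\Proof Let $K$ be the canonical family of $f$, so that $|K|_{r/4,e}\le\nu$. In $e^{\Delta_Y}K_{X_1}\cdots K_{X_m}$ multiply the block of $Y$ between $X_i$ and $X_j$ by $s_{ij}$, and apply (\ref{BKAR}), first to polynomials and then by continuity. The terms factor over the trees of the forest. Hence $e^{\Delta_Y}f=\Xi(K')$, where $K'_X$ is a sum over partitions of $X$ into sets $X_i$ and over trees on the parts. Each tree edge differentiates its two ends and supplies an entry of $Y$.

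The remaining convolution has a form of norm at most $\|Y\|$, so Lemma \ref{norms}(d) removes it when we pass from radius $r/16$ to $r/8$. Root the tree at the part containing a given vertex and sum from the leaves inwards. By Lemma \ref{norms}(c), a part of degree $j$ contributes at most $j!(8/r)^j\nu$, and each edge contributes $\|Y\|_1$. By (\ref{cayley}),
$$
|K'|_{r/16,e}\le\sum_{m\ge1}8^m\nu^m\big(64\|Y\|_1/r^2\big)^{m-1}\le C\nu .
$$
Lemma \ref{KP} gives $e^{\Delta_Y}f=e^zf'$ with $|z|\le C\nu n$ and $[f']_{r/16}\le C\nu$. Let $\sigma$ be the part of $\log f'$ of degrees one and two. It consists of the corresponding terms of the canonical family of $f'$, less half the sum of the squares of its linear terms at single vertices. The bounds on $\zeta$ and $\Sigma$ follow.

It remains to estimate $f_+=e^{-\sigma}f'$. Write $-\sigma=\sum_v\sigma_v+\sum_{v<w}\sigma_{vw}$ according to the vertices involved. By (\ref{BKAR}), $e^{-\sigma}=\Xi(K'')$, where $K''_{\{v\}}=e^{\sigma_v}-1$ and, for $|X|\ge2$,
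$$
K''_X=\sum_{T\ {\rm tree\ on}\ X}\int\prod_{vw\in T}\sigma_{vw}\cdot\exp\Big(\sum_{v\in X}\sigma_v+\sum_{v<w\in X}s^T_{vw}\sigma_{vw}\Big)dt .
$$
Apply Lemma \ref{norms}(e), and let $\theta_v$ be one plus the sum of the squares of the four normal variables at $v$. Then $\sigma_v$ is majorized by $C\nu\theta_v$ and $\sigma_{vw}$ by $c_{vw}\sqrt{\theta_v\theta_w}$, where $\sum_wc_{vw}\le C\nu$. The exponent is majorized by $C\nu\sum_{v\in X}\theta_v$. Since ${\mathbb E}\,\theta_v^{j/2}e^{C\nu\theta_v}\le C^{j+1}j!$, (\ref{cayley}) gives $|K''|_{r,e^2}\le C\nu$. The canonical family of $f'$ satisfies the same bound at radius $r/128$.

Multiply the two polymer sums, and group the sets in each term into the components of their intersection graph. Each vertex is covered at most twice, so by Lemma \ref{norms}(a) the norm of a component at radius $r/256$ is at most the product of the norms of its factors at radius $r/128$. Give each set $X$ the additional weight $e^{|X|}$. The components covering a given vertex then have total weight at most $C\nu$. This follows by induction on the depth of a spanning tree, since the branches attached to $X$ contribute at most $\exp(C\nu|X|)\le e^{|X|}$. Lemma \ref{KP} now yields $[f_+]_{r/256}\le C\nu$. \qed

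Let $\cD_M$ be the convex set of weight matrices with $\|Q\|_1<M/4$ and $\|Q\|<M^{-12}/4$.

\begin{prop}\label{leg}
There is $M_0$ such that for every $M\ge M_0$ there is a holomorphic map $Q\mapsto x(Q)$ on $\cD_M$ with $x(0)=\one$, $|x(Q)|_\infty\le CM$, and
$$
Z(Q;x(Q))\ne0,\qquad(\nabla_x\log Z)(Q;x(Q))=2\cdot\one .
$$
Moreover, if $|y|_2\le\tau\sqrt n$ with $\tau\le1$, then
\begin{equation}\label{holder}
\log|Z(Q;x(Q)+y)|\le\log|Z(Q;x(Q))|+C_Mn\sqrt\tau .
\end{equation}
\end{prop}

\Proof Assume at first only that $\|Q\|_1<M$ and $\|Q\|<M^{-12}$.

{\em The iteration.} For a matrix power series $S(s)=\sum_js^jS^{(j)}$ define the submultiplicative norm
$$
|S|_*=\sum_j\max\big(M^{-2j}\|S^{(j)}\|_1,\ M^{11j}\|S^{(j)}\|\big).
$$
Start with $S_0(s)=s\hat Q$ and $f_0$. Given $S_k(s)$, which is divisible by $s^k$, let $Y_k$ be its coefficient of $s^k$, and put $S_k'(s)=S_k(s)-s^kY_k$. Define
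$$
e^{\Delta_{Y_k}}f_k=e^{z_k+\sigma_k}f_{k+1},\qquad S_{k+1}(s)=(I-S_k'(s)\Sigma_k)^{-1}S_k'(s).
$$
For $k=0$ we have $Y_0=0$, and we take $z_0=0$ and $\sigma_0=\sum_v(a_v+b_v-a_v^2/2-b_v^2/2+\psi_v\chi_v)$. For $k\ge1$ we use Lemma \ref{step} with $r_k=M^{-5k}$. We claim that for $k\ge1$,
\begin{gather}
[f_k]_{r_k}\le M^{-14k},\qquad|S_k|_*\le1,\label{ind}\\
|z_k|\le CnM^{-14k},\qquad|\zeta_k|_\infty\le CM^{-9k},\qquad\|\Sigma_k\|_1\le CM^{-4k}.\nonumber
\end{gather}
The series $f_1$ is a product over the vertices, and $[f_1]_{r_1}\le Cr_1^3$. If the first line holds for $k$, then $\|Y_k\|\le M^{-11k}$ and $\|Y_k\|_1\le M^{2k}$. So Lemma \ref{step} applies. It gives the second line, and also $[f_{k+1}]_{r_{k+1}}\le\kappa^{-4}M^{-15}M^{-14k}\le M^{-14(k+1)}$. Furthermore, $|S_0|_*\le1/M$, and each step decreases $1/|S_k|_*$ by at most $\|\Sigma_k\|_1$. These decrements sum to at most $2$, and the claim follows.

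From now on set $s=1$, so that $\|S_k\|\le M^{-11k}$. Put $U_k=e^{\Delta_{S_k}}f_k$. By (\ref{square}),
\begin{equation}\label{rec}
U_k(\varphi)=e^{z_k+p_k(\varphi)}\,U_{k+1}\big((I-S_k'\Sigma_k)^{-1}(\varphi+S_k'\zeta_k)\big).
\end{equation}

{\em The trajectory.} Consider the equations
$$
\pi_k=\sum_{j\ge k}(\zeta_j+\Sigma_jm_{j+1}),\qquad m_k=\sum_{j\ge k}Y_j\pi_j .
$$
By (\ref{ind}), for $k\ge1$ they define a contraction in the norm $\sup_kM^{9k}|\pi_k|_\infty$. The solution satisfies $|\pi_k|_\infty\le CM^{-9k}$ and $|m_k|_\infty\le CM^{-7k}$. The equations for $k=0$ then give $m_0=m_1$ and $|\pi_0-\one|_\infty\le CM^{-7}$. Put $\varphi_k=m_k-S_k\pi_k$. Then $|\varphi_0|_\infty\le CM$, and $|\varphi_k|_2\le C\sqrt nM^{-7k}$ for $k\ge1$.

Direct substitution shows that the affine map in (\ref{rec}) takes $\varphi_k$ to $\varphi_{k+1}$. Let $k\to\infty$ with $n$ fixed. By (\ref{ind}) and Lemma \ref{norms}, $U_k=1+O(nM^{-14k})$ on the Euclidean ball of radius $r_k$, while $|\varphi_k|_2=o(r_k)$. So $U_k(\varphi_k)\to1$ and $\nabla U_k(\varphi_k)\to0$. It follows that
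$$
U_k(\varphi_k)=\exp\sum_{j\ge k}(z_j+p_j(\varphi_j))\ne0,
$$
where the exponent is $O(nM^{-4k})$ for $k\ge1$. Differentiating (\ref{rec}), we see that the vectors $e_k=\nabla\log U_k(\varphi_k)-\pi_k$ satisfy $e_k=(I-\Sigma_kS_k')^{-1}e_{k+1}$. Products of these matrices have norm at most $2$, and $e_k\to0$. Hence $e_0=0$.

The construction is holomorphic in $Q$ and symmetric under $a\leftrightarrow b$. By (\ref{rep}) it provides a point $\tilde x(Q)$, with $|\tilde x(Q)|_\infty\le CM$, at which $Z\ne0$ and $\nabla_x\log Z=2\pi(Q)$, where $|\pi(Q)-\one|_\infty\le CM^{-7}$.

{\em The upper bound.} Displace $\varphi_0$ by a vector of length $O(\tau\sqrt n)$ and apply (\ref{rec}) $k\ge1$ times. The displacement remains $O(\tau\sqrt n)$, and the sum of the $p_j$ changes by $O(n\tau)$. By Lemma \ref{norms}(b),(d), the logarithm of $|U_k|$ at the displaced point is at most $Cn(M^{-4k}+\tau^2M^{10k})$. So $\log|U_0|$ increases by at most $Cn(\tau+M^{-4k}+\tau^2M^{10k})$. Taking the least $k\ge1$ with $M^{-4k}\le\sqrt\tau$ proves (\ref{holder}) for $\tilde x$.

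{\em Normalization.} For $Q\in\cD_M$, the holomorphic map $u\mapsto1/\pi(uQu)$ sends the polydisc $|u-\one|_\infty\le1/2$ to within $CM^{-7}$ of $\one$. By Cauchy's estimate it is a contraction near $\one$. Let $u$ be its fixed point. By (\ref{hom}), $x(Q)=\tilde x(uQu)/u$ has all the required properties. \qed

By the implicit function theorem at $Q=0$ and analytic continuation, $x(Q)$ does not depend on $M$. Define
$$
\Gamma(Q)=\log Z(Q;x(Q))-2\sum_v(x_v(Q)-1)=\sum_{k\ge1}\Gamma_k(Q)=\sum_\omega c(\omega)Q^\omega,
$$
where $\Gamma_k$ is homogeneous of degree $k$. The coefficient $c(\omega)$ is real and depends only on the isomorphism type of $\omega$. Since $x(Q)$ is a stationary point, and by (\ref{hom}),
\begin{equation}\label{env}
\partial_{Q_e}\Gamma=(\partial_{Q_e}\log Z)(Q;x(Q)),\qquad x_v(Q)=1-\tfrac12D_v\Gamma(Q).
\end{equation}
In particular $|D_v\Gamma|\le CM$ on $\cD_M$. Take $M=\eps^{-1/14}$ and apply Cauchy's estimate to $D_v\Gamma(tQ)$ on $|t|=M/41$. For small $\eps$ we obtain
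\begin{equation}\label{decay}
|D_v\Gamma_k(Q)|\le\eps^{k/30}\qquad(k\ge2,\ \ \|Q\|_1\le10,\ \ \|Q\|\le10\eps).
\end{equation}

\subsection{The coefficients}

\begin{lem}\label{coef}
\begin{enumerate}
\item[(a)] A single edge has coefficient $2$. Any other $\omega$ with $c(\omega)\ne0$ is connected and has no bridge.
\item[(b)] A cycle of length $m\ge2$ has coefficient $(-1)^m-1$.
\item[(c)] A $4$-cycle with one of its edges doubled has coefficient $-2$. A $4$-cycle with a pendant double edge has coefficient $2$.
\end{enumerate}
\end{lem}

\Proof The polynomial $Z$ factors over the components of the support of $Q$, so $\Gamma$ is additive over them. If $v,w$ lie in different components, then (\ref{Z}) and (\ref{env}) give $\partial_{Q_{vw}}\Gamma=\frac12\partial_v\partial_wZ/Z=2$. This proves (a).

Suppose that $Q$ consists of one edge $12$ of weight $\beta$. Then $Z=Z_0=x_1^2x_2^2+2\beta x_1x_2$, and $x(Q)=(x,x)$ solves $1/x+x\theta=2$, where $\theta=1/(x^2+2\beta)$. Hence
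$$
x=1-\beta+O(\beta^2),\qquad\theta=1-(1-1/x)^2=1-\beta^2+O(\beta^3).
$$
As $\partial_\beta\Gamma=2\theta$, the double edge has coefficient $0$. Also $\frac12\partial_1^2Z_0/Z_0=\theta$.

Next let $v_1,\ldots,v_m$, $m\ge3$, lie in different components, and put $\theta_i=\frac12\partial_{v_i}^2Z/Z$. Add the path $v_1\cdots v_m$. By (\ref{Z}) and (\ref{env}), the derivative of $\Gamma$ in the closing edge $v_mv_1$, at weight zero, is $2+\frac12\partial_{v_1}\partial_{v_m}\log Z$, less the terms in which a cycle would be closed. Apart from the constant $2$, every term is divisible by the product of the path weights, so the change in $x(Q)$ does not affect the coefficient of this product. Using $\frac12\partial_{v_i}^2\log Z=\theta_i-2$, we find that the coefficient is
$$
\prod_i(\theta_i-2)-\prod_i\theta_i .
$$
For isolated vertices $\theta_i=1$, which gives (b). For $m=4$, with a pendant edge of weight $\beta$ at $v_1$, we get $2-2\theta=2\beta^2+O(\beta^3)$.

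Finally take the path $4123$ with weights $\alpha,\beta,\gamma$. By the same computation, the coefficient of $\alpha\gamma$ in $\partial_{Q_{34}}\Gamma$ is
$$
\tfrac12\partial_1\partial_2\log Z_0-\beta/Z_0=\beta\theta^2-\beta\theta/x^2=-2\beta^2+O(\beta^3).
$$
This proves (c). \qed

\begin{lem}\label{bounds}
Let $k\ge2$ and $\|Q\|_1,\|E\|_1\le10$.
\begin{enumerate}
\item[(a)] The terms of $D_v\Gamma_k(Q)$ of excess at least two have total absolute value at most $C^k\max_e|Q_e|^2$.
\item[(b)] $|D_v\Gamma_k(Q+E)-D_v\Gamma_k(Q)|\le C^k\max_e|E_e|$.
\item[(c)] For real $Q$, one can sample in time $C^k{\rm poly}(n)$ a random variable of absolute value at most $C^k$ with mean $D_v\Gamma_k(Q)$.
\end{enumerate}
\end{lem}

\Proof Let $\omega$ be connected, with $k$ edges, and let $v$ be one of its vertices. Let $\tau_v(\omega)$ count the pairs $(T,\phi)$, where $T$ is a rooted plane tree with $k$ edges and $\phi:V(T)\to V$ sends the root to $v$ and the edges of $T$ onto the multiset $\omega$. Then
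\begin{equation}\label{tau}
\sum_\omega\tau_v(\omega)\,|Q^\omega|\le(4\|Q\|_1)^k .
\end{equation}
Let $m_e$ be the larger degree in $\omega$ of the ends of $e$, and put $W(\omega)=\prod_e(m_e/\omega_e)^{\omega_e}$. We claim that
\begin{equation}\label{cW}
|c(\omega)|\le C^kW(\omega),\qquad W(\omega)\le C^k\tau_v(\omega).
\end{equation}
The first bound is Cauchy's estimate for $D_v\Gamma$ on the polydisc $|Q_e|\le c\,\omega_e/m_e$, which lies in $\cD_{M_0}$. For the second, orient a spanning tree of $\omega$ away from $v$, and orient every other edge away from an end of larger degree. Let $o_w$ be the out-degree of $w$. Order the out-edges at each $w$, and attach them all to one tree node, namely the first node at which the spanning tree reaches $w$. This shows that $\tau_v(\omega)\ge\prod_wo_w!/\prod_e\omega_e!$. On the other hand, $\prod_em_e^{\omega_e}\le\prod_w\deg(w)^{o_w+1}\le e^{4k}\prod_wo_w!$. This proves (\ref{cW}).

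If $\omega$ has excess at least two, then $\phi$ maps at least two nodes to vertices already visited. Restricting (\ref{tau}) accordingly proves (a).

For (b), only bridgeless $\omega$ matter. Deleting one copy of an edge $e$ then leaves a connected multigraph on the same vertices, and changes $W$ by a factor of at most $C^k$. So $|c(\omega)|\le C^k\tau_v(\omega-e)$. Each multigraph $\omega-e$ arises in at most $k^2$ ways, and (\ref{tau}), applied to the matrix with entries $|Q_e|+|E_e|$, gives (b).

For (c), choose $T$ uniformly. Map a child of a node at $w$ to $w'$ with probability $|Q_{ww'}|/10$, and output $0$ with the remaining probability. If $\omega$ is produced, output $\deg_\omega(v)c(\omega)\,{\rm sign}(Q^\omega)/\tau_v(\omega)$ times $10^k$ times the number of trees. Both $c(\omega)$ and $\tau_v(\omega)$ can be computed in time $C^k$ by working modulo the monomials that do not divide $Q^\omega$, in a ring of dimension at most $2^k$. In this ring $x(Q)$ is found by iterating $x\mapsto x+\frac12\nabla\log Z-\one$ from $\one$, and the generating functions $t_w$ of the numbers $\tau_w$ by iterating $t\mapsto1/(\one-Qt)$. In both cases $k$ rounds suffice. \qed

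\subsection{A variational formula}

Call a nonnegative weight matrix $P$ {\em $\eps$-flat} if its row sums lie in $[1-\eps,1+\eps]$ and $B=P-J/n$ satisfies $\|B\|\le\eps$. On the box $\cU=[e^{-1/10},e^{1/10}]^V$ define
\begin{equation}\label{Psi}
\Psi(u)=u\cdot Pu+\frac{|u|_2^2}n-2\sum_v(1+\log u_v)+\Theta(u),\qquad\Theta(u)=\sum_{k\ge2}\Gamma_k(uBu).
\end{equation}
Put $\rho_v(u)=\frac12u_v\partial_v\Theta=\frac12\sum_{k\ge2}D_v\Gamma_k(uBu)$, so that
\begin{equation}\label{grad}
\tfrac12u_v\partial_v\Psi=u_v(Pu)_v-1+u_v^2/n+\rho_v(u).
\end{equation}
Let $\eta=\eps^{1/15}$. By (\ref{decay}), $|\rho_v|\le\eta$ and $|\Theta|\le\eta n$ on the complex polydisc $|u-\one|_\infty\le1/2$. By Cauchy's estimate, the Hessian of $\Theta$ has $\|\cdot\|_1=O(\eta)$ on $\cU$. Since $\Gamma_1(Q)=\one\cdot Q\one$, we have
\begin{equation}\label{Psit}
\Psi_t(u):=\Psi(u)-n(t-\bar u)^2=\Gamma(uBu)+2\sum_v(tu_v-1-\log u_v)-nt^2 .
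\end{equation}
For small $\eps$ the Hessians of $\Psi$ and $\Psi_t$ lie between $I$ and $5I$ on $\cU$.

\begin{prop}\label{var}
For every $0<\beta\le1/4$ there is $\eps>0$ such that the following holds for all large $n$. Let $P$ be $\eps$-flat, and let $u$ satisfy $|\log u|_\infty\le1/20$ and $s_1:=|\nabla\Psi(u)|_\infty\le n^{-\beta}$. Then
$$
h(P)=\Big(1+O\big(e^{-n^{1-\beta}/4}\big)\Big)\int_{|t-\bar u|\le n^{-\beta/2}}\exp\big(\min_\cU\Psi_t\big)\frac{dt}t ,
$$
and $\log h(P)=\Psi(u)+O(ns_1^2+\log n)$.
\end{prop}

\Proof By concavity of the logarithm, $\Psi(u)\ge-n+n(\bar u-1)^2-O(\eta n)$. By convexity of $\Psi$, we have $\Psi(u)\le\Psi(\one)+O(ns_1)\le-n+O(\eta n)$. So $\Psi(u)=-n+O(\eta n)$ and $\bar u=1+O(\sqrt\eta)$.

Let $t=\bar u+\theta$ with $|\theta|\le\theta_0$, a small absolute constant. Put $s=s_1+2|\theta|$, which bounds $|\nabla\Psi_t(u)|_\infty$. Define
$$
\cT(w)=1\big/\big(t\one+Bw+\tfrac12\nabla\Theta(w)\big),\qquad\mbox{so that}\quad\nabla\Psi_t(w)=2/\cT(w)-2/w .
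$$
On $\cU$ the denominators lie in $[1/2,2]$. The map $\cT$ is $C_1$-Lipschitz in $|\cdot|_\infty$, for an absolute $C_1\ge2$, and $O(\eta)$-Lipschitz in $|\cdot|_2$. Apply it $\lfloor\log(1/s)/(2\log C_1)\rfloor$ times to $u$; if $s=0$, keep $u$. The iterates stay within $O(\sqrt s)$ of $u$ in $|\cdot|_\infty$, hence well inside $\cU$. If $\eps$ is small in terms of $\beta$, we reach a point $u'$ with
\begin{equation}\label{resid}
|\nabla\Psi_t(u')|_2\le\sqrt n\,s^{3/\beta}.
\end{equation}
By (\ref{env}) and (\ref{Psit}), every $w\in\cU$ satisfies
\begin{equation}\label{mismatch}
tw-x(wBw)=\tfrac12w\,\nabla\Psi_t(w).
\end{equation}

Suppose first that $|\theta|\le n^{-\beta/2}$. The right side of (\ref{resid}) is then $o(1)$, so further iteration converges to a critical point of $\Psi_t$ in $\cU$. By (\ref{mismatch}) and (\ref{hom}),
$$
e^{-nt^2}Z(B;t\one)=\exp\big(\min_\cU\Psi_t\big).
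$$
By strong convexity this minimum lies between $\Psi(u)-n\theta^2-Cns^2$ and $\Psi(u)-n\theta^2$. So this part of the integral in (\ref{int}) is $\exp(\Psi(u)+O(ns_1^2+\log n))$.

Suppose next that $n^{-\beta/2}\le|\theta|\le\theta_0$, so that $s\le3|\theta|$. Convexity and (\ref{resid}) give $\Psi_t(u')\le\Psi(u)-n\theta^2+ns^{12}$. By (\ref{mismatch}), (\ref{hom}) and (\ref{holder}) with $M=M_0$,
$$
\log\big|e^{-nt^2}Z(B;t\one)\big|\le\Psi_t(u')+Cns^6\le\Psi(u)-n\theta^2/2 .
$$

For the remaining $t$ we use Lemma \ref{norms}(f), together with $Z(B;0)=0$ and Schwarz's lemma when $t\le\sqrt\eps$. These $t$ contribute at most $e^{-n-cn}$, with $c>0$ absolute. Finally, the weight of the Hamilton paths with two given ends is half a coefficient of $Z(B;\cdot)$. So Lemma \ref{norms}(f) and Cauchy's estimate give $|h(B)|\le n^2(C\eps)^{n-1}$. Substituting in (\ref{int}) completes the proof. \qed

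\subsection{Locating the minimizer}

Let $G$ be as in Theorem \ref{th1}. Then $P=A_G/d$ is $\eps$-flat with $\eps=2/C_0$, and $n>d\ge1/\eps$. Let $u$ minimize $\Psi$ on $\cU$. We show that $|\log u|_\infty\le1/40$ if $C_0$ is large.

Put $g_v=\rho_v(u)+u_v^2/n$ and $K=\lceil60\log d/\log(1/\eps)\rceil$. We bound the terms of $\rho_v$ of degree above $K$ by (\ref{decay}), and those of excess at least two by Lemma \ref{bounds}(a). By Lemma \ref{coef}, only odd cycles remain. Since $|B_e|\le P_e+1/n$, we obtain
\begin{equation}\label{source}
|g|\le C^K(\mu+\zeta\one),\qquad\mu_v=\sum_{1\le i\le K/2}(P^{2i+1})_{vv},\qquad\zeta=d^{-2}+n^{-1}.
\end{equation}

Let $f^\pm=u^{\pm1}$. We claim that
\begin{equation}\label{subsol}
f^\pm\le Pf^\mp+2|g| .
\end{equation}
If $u_v$ is not at the lower end of its range, then $\partial_v\Psi\le0$. By (\ref{grad}) and Jensen's inequality, $u_v\le(1+|g_v|)/(Pu)_v\le(Pu^{-1})_v+2|g_v|$. If $u_v$ is not at the upper end, then $\partial_v\Psi\ge0$, so $1/u_v\le(Pu)_v+2|g_v|$. In the two excluded cases the corresponding inequality is trivial.

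Put $z=\max(f^+,f^-)-\one\ge0$, and note that $f^++f^--2\cdot\one\le z$. Let $N_m$ be the entrywise minimum of $P^m$ and $P^{m+1}$. Iterate (\ref{subsol}) $m$ times and $m+1$ times, and average the two results. The common part $N_m$ acts once on $f^+$ and once on $f^-$, whence
$$
z\le\tfrac12(P^m+P^{m+1}-N_m)z+2\sum_{j=0}^mP^j|g| .
$$
Average this over $m\ge1$ with weights $2^{-m}$. With
$$
T=\sum_{m\ge1}2^{-m-1}(P^m+P^{m+1}-N_m),\qquad b=\sum_{m\ge1}2^{-m}N_m\one,
$$
we get $z\le Tz+4\sum_{j\ge0}2^{-j}P^j|g|$, where $T$ is nonnegative and $T\one=\one-b/2$.

The point is that the loss $b$ controls the odd cycles. All entries of $P^i$, $i\ge1$, are at most $1/d$. So
$$
(P^{2i+1})_{vv}=\sum_w(P^i)_{vw}(P^{i+1})_{vw}\le(N_i\one)_v/d .
$$
Also $P^jN_i\le N_{i+j}$ entrywise. Hence $\sum_j2^{-j}P^j\mu\le2^{K+1}b/d$, and (\ref{source}) gives
$$
z\le Tz+\alpha(b/d+\zeta\one),\qquad\alpha=C^K\le d^{\delta/2},
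$$
where the last inequality holds for large $C_0$. Thus $z'=z-(2\alpha/d)\one$ satisfies $z'\le Tz'+\alpha\zeta\one$.

Iterate this inequality $\lceil\log n\rceil$ times. Entrywise, $T$ is at most an average of positive powers of $P$. Therefore
$$
|z|_\infty\le2\alpha/d+\alpha\zeta\lceil\log n\rceil+\bar z+\eps^{\log n}\sqrt n .
$$
Strong convexity gives $|u-\one|_2\le C|\nabla\Psi(\one)|_2\le C\eta\sqrt n$, so $\bar z=O(\eta)$. By assumption $\log n\le d^{2-2\delta}$. Hence all four terms tend to zero as $C_0\to\infty$, as required.

In particular $\nabla\Psi(u)=0$. Proposition \ref{var} with $\beta=1/4$, and the identity $h(G)=d^nh(P)$, prove the first part of Theorem \ref{th1}.

For the second part, note that $\sum_vD_v\Gamma_k=2k\Gamma_k$. By (\ref{decay}), to evaluate $\Psi$, $\Psi_t$ and their gradients within $(\xi/n)^C$ we only need degrees $k=O(\log(n/\xi))$. By Lemma \ref{bounds}(c) and averaging, this takes time polynomial in $n/\xi$, with failure probability $e^{-n/\xi}$. The Hessians lie between $I$ and $5I$, so projected gradient descent with these approximate values finds the minimizers and the minima to inverse polynomial accuracy.

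We first find a point satisfying the hypotheses of Proposition \ref{var}. We then evaluate the integral in that proposition by a Riemann sum. Polynomially many nodes suffice, as $\min_\cU\Psi_t$ is $O(n)$-Lipschitz in $t$. The error term of the proposition is $o(\xi)$, and Theorem \ref{th1} follows. \qed

\section{Proof of Theorem \ref{th2}}\label{sec5}

We again begin with an outline.
\begin{enumerate}
\item We construct a layered expander $R$ in which every second layer of edges is rich in $4$-cycles.
\item We solve the equation $\nabla\Psi=0$ for $R$ and find that the $4$-cycles produce a drift, which builds up over the layers.
\item We deduce that a linear forest of $R$ pays a large penalty for each path with ends in the first layer.
\item We attach a hard instance of the path cover problem to that layer.
\end{enumerate}
Throughout, $d$ is large and $o(1)$ refers to $d\to\infty$. Let $N_0\ge\exp(d^{2+\delta})$ be the order of the instance of Lemma \ref{gap}. Put
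$$
D=\lfloor d^{\delta/10}\rfloor,\qquad L=d^2D^4 .
$$
Choose $a\equiv d\pmod D$ with $|a-d/D|\le D$, and put $a'=(d-a)/D$.

\subsection{The layered graph}

Choose a prime $p\equiv1\pmod4$ in $[\sqrt d,2\sqrt d]$. By Linnik's theorem there is a prime $\ell\le N_0^C$ with $\ell\equiv1$ modulo $4pa(d-a)^LN_0$. Let $X$ be the graph of Lemma \ref{LPS}, and let $n_L$ be its order.

The graph $R$ has layers $V_1,\ldots,V_L$ of sizes $n_i=n_L(a/(d-a))^{L-i}$. These are multiples of $2a$. Its order $n$ satisfies
\begin{equation}\label{sizes}
N_0^3\le n\le N_0^C,\qquad n/n_1\le\exp(d^{2+\delta/2})\le n^{o(1)} .
\end{equation}
The edges form classes $E_1,\ldots,E_L$ and are partitioned into {\em tiles}.
\begin{itemize}
\item For $i<L$, the class $E_i$ joins $V_i$ to $V_{i+1}$, with degree $d-a$ on $V_i$ and degree $a$ on $V_{i+1}$.
\item For odd $i<L$ its tiles are single edges. For even $i<L$ they are copies of $K_{a,a'}$, called {\em gadgets}, with $a$ vertices in $V_i$. Each vertex of $V_i$ lies in $D$ of these gadgets and each vertex of $V_{i+1}$ in one.
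\item The class $E_L$ is $(d-a)$-regular on $V_L$. Its tiles are $\lfloor(d-a)/(p+1)\rfloor$ spanning copies of $X$, and single edges.
\end{itemize}
So all degrees equal $d$, except on $V_1$, where they equal $d-a$. Put $r=\lfloor\frac1{100}\log_dn\rfloor$.

\begin{lem}\label{girth}
The tiles can be placed, in polynomial time, so that $R$ is simple, every cycle of length at most $4r$ lies in a gadget, and the ball of radius $r$ around a vertex, with its edge classes, depends only on the layer of that vertex.
\end{lem}

\Proof We use a switching argument in the style of Erd\H os and Sachs \cite{ES}. Represent a placement by an auxiliary graph. It consists of $V(R)$, disjoint copies of the tiles, and a {\em link} from each tile vertex to its position in $V(R)$. The type of a link records its class and its layer, and in class $L$ also which copy of $X$, if any, it belongs to. The requirements above prescribe only the number of links of each type at each vertex. Start with any such assignment.

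Call a cycle {\em bad} if it uses a link. Suppose that the shortest bad cycle has length $g\le12r$, and let $xv$ be a link on it, with $v\in V(R)$. There are at least $n_1>(d+1)^{12r+3}$ links of the same type. So one of them, $x'v'$, is at distance more than $12r$ from $xv$. Replace these two links by $xv'$ and $x'v$.

A cycle through exactly one new link has length more than $12r$. A cycle through both either contains a path of length more than $12r$, or contains a path from $x$ to $v$ and a path from $x'$ to $v'$. Each of the latter paths formed a bad cycle with an old link, so the new cycle has length at least $2g$. Thus the number of bad cycles of length $g$ drops, and no shorter ones appear. There are only polynomially many cycles of length at most $12r$, so we can eliminate all bad ones. The tiles then meet locally in a tree-like pattern. As $X$ has girth more than $12r$, the lemma follows. \qed

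For $q\in{\mathbb C}^L$ with $|dq-\one|_\infty\le1/2$, let $Q(q)$ give weight $q_i$ to the edges of $E_i$. Each class $E_i$ with $i<L$ has norm at most $\sqrt{ad}$, and the classes of the same parity are vertex disjoint. The adjacency matrix of $E_L$ is within $O(d^{3/4})$ of $(d-a)J_{V_L}/n_L$ in norm. Also $n_L/n=1-O(1/D)$. Therefore
\begin{equation}\label{flat}
\|Q(q)-dq_LJ/n\|=O(D^{-1/2}).
\end{equation}
By (\ref{decay}) and Lemma \ref{bounds}(b),
\begin{equation}\label{small}
|D_v\Gamma_k(Q(q))|\le d^{-ck}+C^k/n\qquad(k\ge2).
\end{equation}
Note that $C^r=n^{o(1)}$, while $d^{-cr}\le n^{-c'}$ for some $c'=c'(\delta)>0$.

\subsection{The drift}

By Lemma \ref{girth}, the polynomial $\varrho_i(q)=\frac12\sum_{k=2}^rD_v\Gamma_k(Q(q))$ is the same for all $v\in V_i$. For $0\le w\le L^{-2}$ consider the system
\begin{equation}\label{level}
aq_{i-1}+(d-a)q_i+\varrho_i(q)=1-w\,1_{i=1}\qquad(1\le i\le L,\ \ q_0=0).
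\end{equation}
Rewrite it as $dq_i=1-w1_{i=1}+a(q_i-q_{i-1})-\varrho_i(q)$. By (\ref{small}) and Cauchy's estimate, the right side is a contraction on $|dq-\one|_\infty\le1/4$, with ratio $o(1)$. So there is a real solution $q(w)$, and
\begin{equation}\label{lip}
|dq(w)-\one|_\infty\le d^{-c},\qquad|dq(w)-dq(0)|_\infty\le2w .
\end{equation}
Let $q=q(0)$. Define $z_i>0$ by $z_L^2=dq_L$ and $z_iz_{i+1}=dq_i$. Regarding $z$ as a vector that is constant on each layer, we have $Q(q)=zA_Rz/d$.

\begin{lem}\label{drift}
$\log z_1=-(\frac12+o(1))D^2$.
\end{lem}

\Proof By (\ref{small}) there is a constant $k_0$ such that the terms of $\varrho_i$ of degree above $k_0$ sum to $O(d^{-3})$. For $e\in E_i$ put $\gamma_i=\frac12\sum_{k=2}^{k_0}\partial_{Q_e}\Gamma_k(Q(q))$; this does not depend on the choice of $e$. By (\ref{level}), the numbers $y_i=dq_i(1+\gamma_i)$ satisfy $ay_{i-1}+(d-a)y_i=d+O(d^{-2})$, with $y_0=0$. Hence
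\begin{equation}\label{flux}
dq_i(1+\gamma_i)=1-\Big(\frac{-a}{d-a}\Big)^i+O(d^{-3}).
\end{equation}

A multigraph with $j$ vertices has $O(d^{j-2})$ copies through $e$. So each type of excess $m$ contributes $O(d^{-m})$ to $\gamma_i$. All short cycles are even, so by Lemma \ref{coef}(a),(b) the types of excess below two contribute nothing. Thus $\gamma_i=O(d^{-2})$ for all $i$.

Now let $k_1\le i\le L-k_1$, where $k_1$ is a large constant. By (\ref{flux}), all weights near $e$ equal $(1+O(d^{-2}))/d$. Up to an error $O(d^{-3})$ in $\gamma_i$, we may replace them by $1/d$ and keep only the types of excess two.

If the underlying simple graph of a type is a tree, its number of copies through $e$ is independent of $i$ up to a factor $1+O(1/d)$. Otherwise each of its $2$-connected blocks lies in a gadget, and a block with $j$ vertices reduces the number of copies by a factor $O(D^{2-j})$. Up to an error $O(d^{-2}D^{-3})$, we are left with the types having just one such block, a $4$-cycle. These are the two types in Lemma \ref{coef}(c).

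An edge of a gadget lies in $N_4=(a-1)(a'-1)$ four-cycles. There are three contributions.
\begin{itemize}
\item The edge $e$ lies on a $4$-cycle with a doubled edge. The multiplicities of $e$ over the four choices of that edge sum to $5$. For even $i$ this gives $\frac12\cdot(-2)\cdot5N_4/d^4$, and for odd $i$ nothing.
\item The edge $e$ lies on a $4$-cycle with a pendant double edge, for which there are $4(d-2)$ choices. For even $i$ this gives $\frac12\cdot2\cdot4(d-2)N_4/d^5$, and for odd $i$ nothing.
\item The edge $e$ is itself the pendant double edge. One of its ends lies in $D$ gadgets and the other in one. So there are $dN_4/2+O(N_4)$ choices of the $4$-cycle, whatever the parity of $i$.
\end{itemize}
Since $-5+4=-1$ and $N_4=(1+o(1))d^2/D^2$, we obtain
$$
\gamma_i=\gamma_*-\frac{1_{i\ {\rm even}}+o(1)}{d^2D^2},
$$
with $\gamma_*$ independent of $i$. Finally, $\log z_1=\sum_{i<L}(-1)^{i+1}\log(dq_i)\pm\log z_L$. By (\ref{flux}) this equals $-(\frac12+o(1))L/(d^2D^2)+O(1)$. \qed

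\subsection{Linear forests with ends in the first layer}

\begin{lem}\label{penalty}
Let $\Lambda=e^{D^2/2}$. Then $h(R)>0$. The number of linear forests of $R$ with $j$ paths, in which all but at most one of the $2j$ path ends lie in $V_1$, is at most $e^{3n_1}\Lambda^{1-j}h(R)$.
\end{lem}

\Proof Let $w=L^{-2}$. Define a positive vector $u$, with value $u_i$ on $V_i$, by $uQ(q)u=Q(q(w))$. By (\ref{lip}), $|\log u|_\infty=O(Lw)=o(1)$. Consider the matrices
$$
P=Q(q),\qquad P'=P+\frac w{u_1^2n_1}J_{V_1}+\frac J{n^2},
$$
and let $\Psi,\Psi'$ be their functions (\ref{Psi}). By (\ref{flat}) and (\ref{lip}), both matrices are $d^{-c}$-flat.

The matrix $u(P'-J/n)u$ differs from $Q(q(w))$ by a matrix with bounded row sums and entries $O(1/n_1)$. Use Lemma \ref{bounds}(b) for degrees up to $r$, and (\ref{decay}) for higher degrees. By (\ref{grad}), (\ref{level}) and (\ref{sizes}), we get $|\nabla\Psi'(u)|_\infty\le n^{-\beta}$ for some $\beta=\beta(\delta)\in(0,1/4]$. In the same way, $|\nabla\Psi(\one)|_\infty\le n^{-\beta}$ and $\Psi'(\one)=\Psi(\one)+O(wn_1+n^{1-\beta})$.

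For large $d$, Proposition \ref{var} therefore applies to both matrices. In particular $h(P)>0$, so $h(R)>0$. Convexity gives $\Psi'(u)\le\Psi'(\one)+n^{1-\beta}$. Since $n^{1-\beta}=o(n_1)$, we conclude that $h(P')\le e^{n_1}h(P)$.

Now divide each entry $(v,v')$ of both matrices by $z_vz_{v'}/d$. This multiplies $h(P)$ and $h(P')$ by the same factor. It turns $P$ into $A_R$ and $P'$ into a matrix $A_R+E$, so
$$
h(A_R+E)\le e^{n_1}h(R).
$$
By Lemma \ref{drift}, the off-diagonal entries of $E$ inside $V_1$ are at least $\Lambda/n_1$. All off-diagonal entries of $E$ are at least $n^{-3}$, because $z_i\le e^L\le\sqrt n$.

A forest as in the lemma can be completed to a Hamilton cycle of the complete graph in at least $(j-1)!/2$ ways. At least $j-1$ of the $j$ added edges lie inside $V_1$. So in the expansion of $h(A_R+E)$ this forest accounts for at least $\frac12(j-1)!\,n^{-3}(\Lambda/n_1)^{j-1}$. The bound follows from $n_1^{j-1}/(j-1)!\le e^{n_1}$. \qed

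\subsection{The reduction}

Take an instance of Lemma \ref{gap}, and add a twin of one vertex. A Hamilton cycle becomes a Hamilton path between the twins, and $pc$ changes by at most one. Chain together an even number of copies of this graph, joining a twin in each copy to the other twin in the next. By (\ref{sizes}) we can obtain in this way a graph $H$ of bounded degree and of even order
$$
N\in[an_1/(4d),\ an_1/(2d)],
$$
with two distinguished vertices $s,t$. In the positive case $H$ has a Hamilton path from $s$ to $t$. In the negative case $pc(H)\ge cN\ge cn_1/D$.

Fix $v\in V_1$. For each edge $vv'$ of $R$ form a graph $G$ from the disjoint union of $R$ and $H$, as follows. Delete $vv'$ and add $sv$ and $tv'$. Raise the degrees in $H$ to $d$ by edges to $V_1\setminus\{v\}$, spread as evenly as possible. Each vertex of $V_1$ now lacks between $a/3$ and $a$ edges, and the total deficiency is even. Since $n_1\gg a^2$, the Erd\H os--Gallai theorem lets us supply these edges by a simple graph on $V_1$.

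The graph $G$ is $d$-regular. The edges added and deleted have norm $O(\sqrt{ad})$, and $N=O(n/D)$. By (\ref{flat}), the non-trivial eigenvalues of $G$ are therefore $O(d/\sqrt D)$, which is at most $d^{1-\delta/30}$.

Let $h^*(H)$ be the maximum of $h(G)$ over the choices of $v'$. Some edge $vv'$ lies in at least $h(R)/d$ Hamilton cycles of $R$, and a Hamilton path from $s$ to $t$ can be substituted for it. So in the positive case
\begin{equation}\label{yes}
h^*(H)\ge h(R)/d .
\end{equation}

On the other hand, consider any Hamilton cycle of $G$. Its edges in $R$ form a linear forest of $R$, and all path ends lie in $V_1$, except possibly one at $v'$. The cycle passes through $H$ in at least $pc(H)$ segments, so the forest has at least $pc(H)$ paths. Every other edge of the cycle meets $V(H)\cup V_1$, so a given forest arises from at most $d^{Cn_1}$ cycles. By Lemma \ref{penalty}, for every $H$,
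\begin{equation}\label{no}
h^*(H)\le d^{Cn_1}\Lambda^{-pc(H)}h(R).
\end{equation}

Let $H_0$ be a path on $N$ vertices from $s$ to $t$. Both (\ref{yes}) and (\ref{no}) apply to $H_0$. Hence $h^*(H)/h^*(H_0)$ is at least $d^{-Cn_1}$ in the positive case, and at most $d\cdot d^{Cn_1}e^{-cDn_1}$ in the negative case. Since $D\gg\log d$, approximations within a factor $e^{n_1}$ to at most $2d$ values $h(G)$ distinguish the two cases.

For fixed $d$, (\ref{sizes}) gives $n_1\ge|V(G)|\,e^{-d^{2+\delta}}$, and instances with $N_0<\exp(d^{2+\delta})$ have bounded size. This proves the first part of Theorem \ref{th2}. For the second, take $d=\lfloor(\log N_0)^{1/(2+\delta)}\rfloor$. For large $N_0$, (\ref{sizes}) gives $d\ge(\log|V(G)|)^{1/2-\delta}$ and $n_1\ge|V(G)|^{1-\delta}$. \qed

\section{Concluding remarks}\label{sec6}

The proof of Proposition \ref{var} shows that $\min\Psi=-n+O((\lambda/d)^{1/15}n)$. So Theorem \ref{th1} includes the estimate (\ref{kri}) whenever $d/\lambda\to\infty$ and $d\ge(\log n)^{1/2+\delta}$, and in particular at the polylogarithmic degrees asked about in \cite{Kri}. The proof uses no prior result on the existence of Hamilton cycles.

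We have determined the threshold degree only up to a factor $(\log n)^{o(1)}$, and the constant $C_0$ in Theorem \ref{th1} depends on $\delta$. It would be interesting to find the exact order of the threshold, to derandomize the algorithm, and to assume only $\lambda\le(1-\gamma)d$ for a fixed $\gamma>0$. Our hard instances have $\lambda=d^{1-c}$ with $c$ small, and the threshold may well be lower for graphs that are close to Ramanujan.

Finally, the cancellation for even cycles in Lemma \ref{coef}(b) depends on the graph being undirected. For pseudo-random digraphs we expect biases of order $1/d$ to accumulate, which would put the threshold at $d=(\log n)^{1+o(1)}$. We have not proved this.

\end{document}
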